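\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ddbar}{\partial\bar\partial}
\newcommand{\NE}{\overline{\operatorname{NE}}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tS}{\widetilde S}

\title{Minimal Models for Non-K\"ahler Degenerations of Surfaces}
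\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every one-parameter degeneration of compact K\"ahler surfaces of non-negative Kodaira dimension has a minimal model. The total space need not be bimeromorphic to a K\"ahler space, the central fiber may have non-K\"ahler components, and no base change is made. The main step is a version, for degenerate fibers, of the theorem that a surface with even first Betti number is K\"ahler.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The minimal model program for compact K\"ahler $3$-folds was developed in \cite{HP16}, \cite{CHP16} and \cite{DH23}. It has since been extended to all dimensions. Hacon and Xie \cite{HX26} prove the transcendental base point free theorem, and Hu and Liu \cite{HL26} deduce the existence of good minimal models from a result in a preprint of OpenAI. All these arguments start from a K\"ahler class on the ambient space, which is used to select extremal rays and to contract them. For surfaces no such hypothesis is needed, and it is natural to ask to what extent it is needed in dimension $3$.

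The basic test case is a family of surfaces over a disc. The total space is often not K\"ahler even when the general fiber is. Indeed, a K\"ahler class would give a flat class of type $(1,1)$ on all smooth fibers, and a general family of K3 surfaces or tori has no such class. Minimal models of projective degenerations are provided by \cite{Kaw88} and \cite{Mor88}. Without a hypothesis on the total space, the closest earlier work concerns semistable degenerations of surfaces with trivial canonical bundle. Kulikov \cite{Kul77} and Persson and Pinkham \cite{PP81} make the canonical bundle of the total space trivial when the components of the central fiber are K\"ahler. Nishiguchi \cite{Nis88} studied non-K\"ahler components and showed that this conclusion can then fail.

In this article we treat all degenerations of K\"ahler surfaces of non-negative Kodaira dimension. By a \emph{degeneration} we mean a proper surjective holomorphic map $f:X\to\Delta$ with connected fibers, from a normal $3$-fold to a disc, which is smooth outside $X_0=f^{-1}(0)$. We shrink $\Delta$ without further mention.

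\begin{theorem}\label{t-mm}
Let $f:X\to\Delta$ be a degeneration whose general fiber is a K\"ahler surface of non-negative Kodaira dimension. Then there is a degeneration $X'\to\Delta$, bimeromorphic to $X$ over $\Delta$, such that $X'$ has terminal singularities, every component of $X'_0$ is $\Q$-Cartier, and $K_{X'}\cdot C\geq0$ for every compact curve $C\subset X'$.
\end{theorem}

The difficulty is that a curve may be extremal in one component of $X_0$ and move in another. Contractions of the components then do not extend to $X$, and these obstructions can form a cycle. We overcome this by showing that a numerical substitute for a K\"ahler class always exists after blowing up.

\begin{theorem}\label{t-pol}
Let $f:X\to\Delta$ be a degeneration whose general fiber is K\"ahler. After a finite base change, normalization and a projective modification, the following hold.
\begin{enumerate}
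\item $X$ is smooth and $X_0$ has simple normal crossing support.
\item Every component $S$ of $X_0$ carries a $\ddbar$-closed Hermitian metric $\theta_S$, which is K\"ahler if $b_1(S)$ is even.
\item $\int_C\theta_S=\int_C\theta_{S'}$ for every irreducible curve $C\subset S\cap S'$.
\end{enumerate}
\end{theorem}

Theorem \ref{t-mm} gives a form of the Kulikov--Persson--Pinkham theorem which allows terminal singularities but needs no base change. It applies to Enriques and bielliptic surfaces as well.

\begin{corollary}\label{c-kul}
In Theorem \ref{t-mm}, suppose that the general fiber has Kodaira dimension $0$ and that no component of $X_0$ is bimeromorphic to a surface of class VII. Then we can choose $X'$ so that $K_{X'}\sim_\Q0$.
\end{corollary}

We also obtain minimal models of compact $3$-folds outside Fujiki's class $\mathcal C$. Here $a(X)$ denotes the algebraic dimension.

\begin{corollary}\label{c-cpt}
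Let $X$ be a compact complex manifold of dimension $3$. Suppose that either $\kappa(X)=1$, or $\kappa(X)\geq0$ and $a(X)=1$. Suppose also that the general fiber of the Iitaka fibration, respectively of the algebraic reduction, is not bimeromorphic to a primary or secondary Kodaira surface. Then $X$ is bimeromorphic to a compact terminal $3$-fold $X'$ with $K_{X'}\cdot C\geq0$ for every curve $C\subset X'$.
\end{corollary}

\begin{remark}
These results fall short of a minimal model theorem for all compact complex $3$-folds with pseudo-effective canonical bundle. We prove nothing for algebraic dimension $0$, or for fibers with odd first Betti number. Moreover, minimality is tested on curves only. Nishiguchi's example shows that stronger conclusions can fail when components of class VII are present.
\end{remark}

The proof of Theorem \ref{t-pol} has two parts. We first find classes of positive square on the components of $X_0$ whose degrees on the double curves agree. This combines the Hahn--Banach theorem with a Hodge index inequality, as in the work of Buchdahl \cite{Buc99} and Lamari \cite{Lam99} on smooth surfaces. These classes may be negative on some curves. They do not come from a line bundle, or even from a $(1,1)$-class on $X$, so there is no base ideal to blow up. In the second part we construct a replacement for the base ideal by minimizing an Euler characteristic. This is modelled on the variational solution of the non-archimedean Monge--Amp\`ere equation \cite{BFJ15} and on the length computations of \cite{BGJKM20}, both of which start from an ample line bundle. Once Theorem \ref{t-pol} is known, we study extremal rays on surfaces as in \cite{HP16}, and we contract them using thickenings as in \cite{DH23}.

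The article is arranged as follows. Section \ref{s-pre} collects facts on surfaces and contractions. Sections \ref{s-hodge} and \ref{s-pol} contain the two parts of the proof of Theorem \ref{t-pol}. In Section \ref{s-cont} we construct divisorial contractions and flips, and in Section \ref{s-mm} we prove Theorem \ref{t-mm} and its corollaries.

\section{Preliminaries}\label{s-pre}

We use the terminology of \cite{KM98}. For the relative base point free theorem and relative canonical models of projective morphisms of analytic spaces, see \cite{Nak87} and \cite[Theorems 1.8 and 8.1]{Fuj22}. A \emph{curve} is compact, reduced and irreducible.

\subsection{Surfaces}
Every smooth compact complex surface $S$ has a Gauduchon metric $\omega$, that is, a Hermitian metric with $\ddbar\omega=0$. Let $\mathcal A(S)$ be the space of real $\ddbar$-closed $(1,1)$-forms, modulo the forms $i\ddbar u$. It carries the pairing $\alpha\cdot\beta=\int_S\alpha\wedge\beta$. A divisor $D$ defines a class in $\mathcal A(S)$, and $\alpha\cdot D=\int_D\alpha$.

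\begin{theorem}[\cite{Buc99}, \cite{Buc00}]\label{t-buc}
The pairing on $\mathcal A(S)$ is negative definite on $\omega^\perp$. If $\alpha^2>0$, $\alpha\cdot\omega>0$ and $\alpha\cdot C>0$ for every curve $C$, then $\alpha$ contains a positive form.
\end{theorem}

We call $\{\alpha:\alpha^2>0,\ \alpha\cdot\omega>0\}$ the \emph{positive cone}.

\begin{lemma}\label{l-nonproj}
Let $S$ be a smooth compact surface which is not projective.
\begin{enumerate}
\item The curves of $S$ have finitely many classes in $\mathcal A(S)$, and only finitely many curves have negative square.
\item The intersection form on divisors is negative semidefinite.
\item If $\Gamma\geq0$ and $\Gamma^2=0$, then $K_S\cdot\Gamma\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A divisor of positive square would make $S$ projective. Moreover, either $S$ has finitely many curves, or all its curves lie in the fibers of an elliptic fibration \cite[Chapters IV and VI]{BHPV04}. This gives (1) and (2). In (3), $\Gamma$ is orthogonal to all curves by (2), so it is pulled back from a minimal model of $S$. On that model the canonical class is non-negative on curves, by (2) and adjunction.
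\end{proof}

\subsection{Polarizations}
For a component $S$ of the central fiber of a degeneration, let $\tS$ be the minimal resolution of its normalization.

\begin{definition}
A \emph{degree function} on $X$ is a real function $C\mapsto h\cdot C$ on the curves of $X_0$, extended linearly to $1$-cycles, such that for each component $S$ of $X_0$:
\begin{enumerate}
\item if $\tS$ is projective, then the induced function on the curves of $\tS$ is given by a class $h_S\in N^1(\tS)_\R$;
\item otherwise, $h$ takes finitely many values on the curves of $S$.
\end{enumerate}
It is a \emph{polarization} if $h\cdot C>0$ for all curves $C\subset X_0$, and $h_S^2>0$ whenever $\tS$ is projective.
\end{definition}

Every $\Q$-Cartier divisor defines a degree function. Degree functions pull back under modifications and finite covers, by $\pi^*h\cdot C=h\cdot\pi_*C$. Sums of polarizations are polarizations. The metrics in Theorem \ref{t-pol} define a polarization, since a K\"ahler class on a projective surface agrees on curves with an ample $\R$-divisor.

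\begin{lemma}\label{l-pol}
Let $h$ be a polarization on $X$.
\begin{enumerate}
\item If $g$ is a degree function, then $h+\ve g$ is a polarization for $|\ve|\ll1$.
\item If $\pi:W\to X$ is a projective modification and $A$ is $\pi$-ample, then $\pi^*h+\ve A$ is a polarization for $0<\ve\ll1$.
\item If $G=\mu_n$ acts on $X$, covering its action on $\Delta$ by rotations, then $X/G\to\Delta/G$ has a polarization.
\end{enumerate}
\end{lemma}

\begin{proof}
On a non-projective component, (1) and (2) amount to finitely many inequalities. If $\tS$ is projective, then $h_S$ is nef and big, so it is the sum of an ample class and an effective divisor. A small perturbation is therefore positive outside a fixed finite set of curves. This proves (1). It also proves (2) on the components that are not $\pi$-exceptional. An exceptional component is projective over a curve or a point, and $\pi^*h+\ve A$ is ample on it.

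For (3), we average $h$ over $G$. Given a curve $C$ in the central fiber of $X/G$, choose a curve $C'$ mapping onto it with degree $k$, and give $C$ the degree $(h\cdot C')/k$. On a projective component this function is represented by a multiple of the push-forward of an invariant class on a component above it. That class is its pull-back, so its square is positive.
\end{proof}

\subsection{Contraction criteria}
We will use the following results.

\begin{theorem}\label{t-crit}
Let $X$ be a normal complex space.
\begin{enumerate}
\item \textup{(\cite{Gra62}, \cite[Lemma 4.3]{DH23})} A compact $\Q$-Cartier prime divisor $S$ with $-S|_S$ ample can be contracted to a point.
\item \textup{(\cite[Theorem 2]{Fuj74})} Let $A$ be an effective Cartier divisor and $p:A\to A'$ a proper surjective morphism. If $\OO_A(-A)$ is $p$-ample and $R^1p_*\OO_A(-lA)=0$ for all $l>0$, then $p$ extends to a proper morphism on $X$ which is an isomorphism outside $A$.
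\item \textup{(\cite{Rie76})} Let $X\to\Delta$ be a degeneration, and let $\Theta$ be a finite union of curves which can be contracted to points in $X_0$. Then there is a proper bimeromorphic morphism $X\to Z$ over $\Delta$, with $Z$ normal, whose exceptional locus meets $X_0$ exactly in $\Theta$.
\end{enumerate}
\end{theorem}

Contractibility to points is insensitive to nilpotents and to finite surjective maps. So, by \cite{Gra62}, the hypothesis of (3) holds if the curves over $\Theta$ have negative definite intersection matrix on each $\tS$.

\section{A Hodge index theorem for the central fiber}\label{s-hodge}

In this section and the next, $X$ is smooth, the general fiber is K\"ahler, and $X_0=S_1+\dots+S_r$ is a reduced simple normal crossing divisor. We write $t$ for the function $f$.

Fix a Gauduchon metric $\omega_j$ on $S_j$. We take it to be K\"ahler if $b_1(S_j)$ is even, and in an ample class if $S_j$ is projective. After rescaling, $\omega_j^2\geq1$ and $\omega_j\cdot C\geq1$ for every curve $C\subset S_j$. Let $V_j\subset\mathcal A(S_j)$ be spanned by $\omega_j$ and the classes of curves. It is finite dimensional, of signature $(1,\dim V_j-1)$. On $V=\bigoplus V_j$ we use the non-degenerate pairing $\langle L,L'\rangle=\sum_jL_j\cdot L'_j$.

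\begin{definition}
An element $L=(L_j)\in V$ is \emph{matched} if $L_i\cdot C=L_j\cdot C$ for every curve $C\subset S_i\cap S_j$. We denote the space of matched elements by $\Lambda$. For $L\in\Lambda$, the number $L\cdot C$ is defined for every curve $C\subset X_0$.
\end{definition}

Let $\Sigma$ be the dual complex of $X_0$. Its edges $e$ correspond to the double curves $C_e$, and its triangles to the triple points. For a real $1$-cochain $x$, let $x_{j,e}$ be its value on the edge $e$ oriented away from $j$. Put
\[
\xi(x)_j=\sum_{e\ni j}x_{j,e}\,[C_e]\in V_j .
\]
By definition of $\Lambda$, the image of $\xi$ is $\Lambda^\perp$. Since $X_0\sim0$, a vertical divisor $D=\sum d_jS_j$ restricts to
\[
D_j=\sum_{i\neq j}(d_i-d_j)[S_i\cap S_j]
\]
on $S_j$. Thus $(D_j)$ is the image under $\xi$ of the coboundary of $(d_j)$. It lies in $\Lambda\cap\Lambda^\perp$, and we denote it again by $D$.

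\begin{lemma}\label{l-index}
\begin{enumerate}
\item We have $\langle\xi(x),\xi(x)\rangle\leq0$, with equality if and only if $x$ is a cocycle.
\item There is a constant $c$ with the following property. If $b\geq0$ and $\omega_j\cdot D_j\leq b$ for all $j$, then $\max d_j-\min d_j\leq cb$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $X_0\cdot C_e=0$, the two self-intersection numbers of $C_e$ add up to minus the number of triple points on $C_e$. Hence $\sum_j\xi(x)_j^2$ is a sum over the triple points. If $u,v,w$ are the values of $x$ on the cyclically oriented sides of a triangle, its contribution is
\[
-(u^2+v^2+w^2)-2(uv+vw+wu)=-(u+v+w)^2 .
\]

(2) We may assume that $\min d_j=0$. Put $a_{ij}=\omega_j\cdot(S_i\cap S_j)$ for $i\ne j$. The hypothesis gives $a_{ij}d_i\leq b+d_j\sum_{k\neq j}a_{kj}$. Now start from a vertex with $d_j=0$, and use the connectedness of $\Sigma$.
\end{proof}

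The next lemma is the only step in the proof of Theorem \ref{t-pol} that uses the K\"ahler property of the general fiber.

\begin{lemma}\label{l-forms}
Every class in $H^1(\Sigma,\R)$ contains a cocycle $x$ with $\xi(x)=0$.
\end{lemma}

\begin{proof}
Let $Z_0$ be the space of cocycles $x$ with $\xi(x)=0$. By Lemma \ref{l-index}(2) it injects into $H^1(\Sigma,\R)$. So it suffices to show that $\dim Z_0\geq b_1(\Sigma)$.

The space $X$ retracts onto $X_0$. Since $f$ has a section, $\pi_1(X_s)\to\pi_1(X)$ is surjective for $s\neq0$. We get injections
\[
H^1(\Sigma,\R)\subset H^1(X_0,\R)\subset H^1(X_s,\R).
\]
The sheaf $\mathcal E=f_*\Omega^1_{X/\Delta}(\log X_0)$ is locally free. Its fiber $\mathcal E_s$ is $H^0(X_s,\Omega^1_{X_s})$ for $s\neq0$, and its fiber $\mathcal E_0$ injects into the sections of $\Omega^1_{X/\Delta}(\log X_0)|_{X_0}$. As $X_s$ is K\"ahler, $\sigma\mapsto[\operatorname{Re}\sigma]$ is a real isomorphism $\mathcal E_s\to H^1(X_s,\R)$. Let $R_s$ be the preimage of $H^1(\Sigma,\R)$. Let $R_0\subset\mathcal E_0$ be a limit of the $R_s$ in the real Grassmannian along a sequence $s\to0$. Then $\dim_\R R_0=b_1(\Sigma)$.

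Let $\sigma\in R_0$, and let $\sigma_j$ be the induced logarithmic form on $S_j$. Let $S_j^\circ$ be the complement of the double curves. On $S_j^\circ$, the form $\sigma_j$ is a limit of closed forms, so it is closed. A loop in $S_j^\circ$ can be moved into $X_s$, and the classes from $H^1(\Sigma,\R)$ vanish on it. Hence $\operatorname{Re}\sigma_j=du_j$ for a pluriharmonic function $u_j$ on $S_j^\circ$, and the residues $x_{j,e}$ of $\sigma_j$ along the $C_e$ are real.

If $z_e$ are local equations of the $C_e$, then $u_j-\sum x_{j,e}\log|z_e|$ is smooth. By the Poincar\'e--Lelong formula, $\sum_ex_{j,e}[C_e]=0$ in $\mathcal A(S_j)$. Near a point where $t=\prod z_i$, write $\sigma=\sum\rho_i\,dz_i/z_i$ modulo holomorphic forms and $dt/t$. The residue of $\sigma_j$ along $S_i\cap S_j$ is $\rho_i-\rho_j$. Thus $x$ is a cocycle, and $x\in Z_0$. If $x=0$, then each $u_j$ is pluriharmonic on $S_j$, hence constant, and $\sigma=0$. So $R_0$ injects into $Z_0$.
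\end{proof}

\begin{proposition}\label{p-H}
There is $H\in\Lambda$ such that every $H_j$ lies in the positive cone.
\end{proposition}

\begin{proof}
Otherwise we can separate $\Lambda$ from the product of the positive cones. These cones are self-dual. So there is a non-zero element $\xi(x)\in\Lambda^\perp$ whose components all lie in the closed positive cones. By Lemma \ref{l-index}(1), $x$ is a cocycle. By Lemma \ref{l-forms}, $\xi(x)=D$ for a vertical $\R$-divisor $D$. Since $\omega_j\cdot D_j\geq0$ for all $j$, Lemma \ref{l-index}(2) applied to $-D$ shows that $D$ is a multiple of $X_0$. Thus $\xi(x)=0$, a contradiction.
\end{proof}

\section{Existence of polarizations}\label{s-pol}

For a curve $C\subset X_0$, let $|C|$ be the largest of the numbers $\omega_j\cdot C$ with $C\subset S_j$. We extend $|\cdot|$ linearly to $1$-cycles. The following proposition is the heart of the article.

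\begin{proposition}\label{p-main}
There are constants $\ve,\delta,c>0$ such that for every large integer $m$ there exist
\begin{itemize}
\item a class $L\in\Lambda$,
\item a coherent ideal $I\subset\OO_X$, with $\OO_X/I$ supported on a subset of $X_0$ of dimension at most $1$, and
\item a finite set $\mathcal B$ of curves $C\subset X_0$ with $|C|>\delta m$,
\end{itemize}
with the following properties. Let $\pi:W\to X$ be a projective log resolution of $I$ and $X_0$. Write $I\OO_W=\OO_W(-E)$ and $M=\pi^*L-E$. Then:
\begin{enumerate}
\item on the strict transform of each $S_j$, the class $M$ lies in the positive cone;
\item $M\cdot\Gamma\geq\frac12\ve m|\pi_*\Gamma|$ for every curve $\Gamma\subset W_0$ with $\pi(\Gamma)\notin\mathcal B$;
\item $M\cdot\Gamma\geq-cm|\pi_*\Gamma|$ for every curve $\Gamma\subset W_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $H$ as in Proposition \ref{p-H}, and define $\delta>0$ by $\delta^2=\langle H,H\rangle/4r$. We will take $\ve\in(0,1)$ small and then $m$ large. The constants in the symbols $O(\cdot)$ depend only on $X$, the $\omega_j$ and $H$.

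The class of an effective divisor $N$ on $S_j$ has norm $O(|N|)$, and divisors of bounded degree have finitely many classes. This is standard if $S_j$ is projective, and follows from Lemma \ref{l-nonproj} otherwise.

Let $\mathcal F$ be a coherent sheaf supported on a subset of $X_0$ of dimension at most $1$, and let $[\mathcal F]$ be its $1$-cycle. For $L\in\Lambda$ we put
\[
\chi_L(\mathcal F)=\chi(\mathcal F)+L\cdot[\mathcal F]-\ve m\,|[\mathcal F]| .
\]
This is additive in exact sequences.

\medskip\noindent\emph{Step 1: subtracting a Cartier divisor.}
Consider pairs $(G,D)$, where $G\geq0$ is a Cartier divisor on $X_0$ and $D=\sum d_jS_j$ has integer coefficients, such that
\begin{equation}\label{e-adm1}
\omega_j\cdot(mH-G-D)_j\geq0\quad\text{for all }j .
\end{equation}
The pair $(0,0)$ is one of them. We consider $D$ modulo $X_0$. By Lemma \ref{l-index}(2), we may assume that $d_j=O(m)$, and then $|G|=O(m)$. Adjunction gives $\chi(\OO_G)=-\frac12\langle G,G\rangle-\frac12K_X\cdot G$. So $\chi_{mH}(\OO_G)$ takes finitely many values on these pairs. Fix $G$ for which it is minimal, and put
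\[
L^0=mH-G,\qquad\lambda=\frac{\langle L^0,L^0\rangle}{2r}.
\]
Since $\chi_{mH}(\OO_G)\leq0$, we have $\langle L^0,L^0\rangle\geq m^2\langle H,H\rangle-O(\ve m^2)-O(m)$. Thus we may assume that
\begin{equation}\label{e-lambda}
\lambda\geq\delta^2m^2 .
\end{equation}
Let $G'\geq0$ be a Cartier divisor on $X_0$ such that $(G+G',D)$ satisfies \eqref{e-adm1}. Since $\langle D,G'\rangle=0$, the choice of $G$ gives
\begin{equation}\label{e-cartier}
\chi_{L^0-D}(\OO_{G'})=\chi_{mH}(\OO_{G+G'})-\chi_{mH}(\OO_G)\geq0 .
\end{equation}

\medskip\noindent\emph{Step 2: the functional.}
Now consider pairs $(D,I)$, with $D$ as above and $I\subset\OO_X$ a coherent ideal. We require $\OO_X/I$ to be supported on finitely many points of $X_0$ and curves $C\subset X_0$ with $|C|\leq\delta m$. Write
\[
L=L^0-D,\qquad I\OO_{S_j}=\OO_{S_j}(-N_j)\,\mathfrak b_j,
\]
where $N_j\geq0$ is a divisor and $\mathfrak b_j$ has finite colength. We call $(D,I)$ \emph{admissible} if
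\[
\omega_j\cdot(L_j-N_j)\geq0\quad\text{for all }j .
\]
Admissible pairs with $I=\OO_X$ exist by Step 1. If $(D,I)$ is admissible, then $(G,D)$ satisfies \eqref{e-adm1}. Hence $L$ has norm $O(m)$, and $|N_j|=O(m)$. Define
\begin{gather*}
P(D)=\sum_jd_j\Big(\tfrac12(L^0_j)^2-\tfrac12L^0_j\cdot D_j+\tfrac16D_j^2-\lambda\Big),\\
\Phi(D,I)=P(D)+\chi_L(\OO_X/I).
\end{gather*}
As $L^0$ is matched, $L^0_j\cdot S_i|_{S_j}$ is symmetric in $i$ and $j$. It follows that
\begin{equation}\label{e-grad}
\partial P/\partial d_j=\tfrac12L_j^2-\lambda .
\end{equation}
These derivatives add up to $0$, because $\langle L,L\rangle=\langle L^0,L^0\rangle$. So $\Phi$ depends on $D$ only modulo $X_0$.

\begin{claim}\label{cl-bdd}
For fixed $m$, the function $\Phi$ is bounded below on admissible pairs.
\end{claim}

\begin{proof}
The term $P(D)$ takes finitely many values. For $a\geq0$, let $Y_a\subset X_0$ be defined by $(I:t^a)+(t)$. Then $Y_0\supset Y_1\supset\cdots$, and the $\OO_{Y_a}$ are the graded pieces of the $t$-adic filtration of $\OO_X/I$. Thus
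\[
\chi_L(\OO_X/I)=\sum_a\chi_L(\OO_{Y_a}).
\]
At the generic point of a curve, a general element of $I$ has minimal order on every component through that curve. So $[Y_a]\leq[Y_0]\leq\sum N_j$. Filter $\OO_{X_0}$ by the line bundles $\OO_{S_j}(-\sum_{i<j}S_i)$. Riemann--Roch and the Hodge index theorem, applied to the induced quotients, give $\chi_L(\OO_{Y_a})\geq-O(m^2)$. It remains to bound the number of negative terms.

Suppose that $Y_a=Y_{a+1}$. We show that $\chi_L(\OO_{Y_a})\geq0$. Put $J=(I:t^a)$. Then $(J:t)\subset J+(t)$, so $\OO_X/(J+(t^2))$ is flat over $\C[t]/(t^2)$. Let $R$ be a local ring of $X$ at a point of $Y_a$. By flatness, a free resolution of this module over $R/(t^2)$ reduces to a free resolution of $\OO_{Y_a}$ over $R/(t)$. The differentials of the latter lift to $R$ so that their compositions are divisible by $t^2$. In other words, its Eisenbud operator vanishes. Since $R$ is regular, this operator induces isomorphisms
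\[
\operatorname{Tor}_{i+2}^{R/(t)}(\OO_{Y_a},\C)\cong\operatorname{Tor}_i^{R/(t)}(\OO_{Y_a},\C)\qquad\text{for }i\gg0,
\]
see \cite{Eis80}. Hence $\OO_{Y_a}$ has finite projective dimension over $\OO_{X_0}$.

By MacRae's theorem \cite{Mac65}, an ideal of finite projective dimension which contains a non-zerodivisor is the product of a unique invertible ideal and an ideal of grade at least $2$. So there is a Cartier divisor $G'\subset Y_a$ on $X_0$ such that the kernel of $\OO_{Y_a}\to\OO_{G'}$ has finite length. We have $G'_j\leq N_j$, so $(G+G',D)$ satisfies \eqref{e-adm1}. By \eqref{e-cartier}, $\chi_L(\OO_{Y_a})\geq\chi_L(\OO_{G'})\geq0$.

Thus a negative term has $Y_a\neq Y_{a+1}$. The decreasing cycles $[Y_a]$ take $O(m)$ values. While the cycle stays constant, $\chi_L(\OO_{Y_a})$ drops by at least $1$ whenever $Y_a\neq Y_{a+1}$. Therefore there are $O(m^3)$ negative terms.
\end{proof}

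From now on, fix an admissible pair $(D,I)$ with $\Phi(D,I)\leq\inf\Phi+1$. Enlarging $I$ preserves admissibility, and so
\begin{equation}\label{e-sub}
\chi_L(\mathcal F)\leq1\quad\text{for every coherent subsheaf }\mathcal F\subset\OO_X/I .
\end{equation}

\medskip\noindent\emph{Step 3: positivity on the components.}
Put
\[
v_j=(L_j-N_j)^2-2\len(\OO_{S_j}/\mathfrak b_j).
\]

\begin{claim}\label{cl-vol}
We have $\omega_j\cdot(L_j-N_j)>\delta m$ and $v_j\geq\lambda$ for every $j$.
\end{claim}

\begin{proof}
Let $\mathcal Q=\OO_X/I$. Multiplication by the equation of $S_j$ gives an exact sequence
\[
0\to\mathcal K(-S_j)\to\mathcal Q(-S_j)\to\mathcal Q\to\mathcal Q|_{S_j}\to0
\]
with $\mathcal K\subset\mathcal Q$ and $[\mathcal K]=[\mathcal Q|_{S_j}]=N_j$. We take Euler characteristics, and use \eqref{e-sub} and Riemann--Roch on $S_j$:
\begin{align*}
S_j\cdot[\mathcal Q]&=\chi_L(\mathcal Q|_{S_j})-\chi_L(\mathcal K)+S_j\cdot N_j\\
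&\geq L_j\cdot N_j-\tfrac12N_j^2+\len(\OO_{S_j}/\mathfrak b_j)-O(\ve m^2)-O(m).
\end{align*}
For a non-empty set $T$ of indices, let $S_T=\sum_{j\in T}S_j$. By \eqref{e-grad} and \eqref{e-lambda}, for $\ve$ small and $m$ large,
\begin{equation}\label{e-twist}
\begin{aligned}
\Phi(D+S_T,I)-\Phi(D,I)&=\sum_{j\in T}\Big(\tfrac12L_j^2-\lambda-S_j\cdot[\mathcal Q]\Big)+O(m)\\
&\leq\sum_{j\in T}\Big(\tfrac12v_j-\tfrac34\lambda\Big).
\end{aligned}
\end{equation}

Suppose that $T=\{j:\omega_j\cdot(L_j-N_j)\leq\delta m\}$ is non-empty. Then $(D+S_T,I)$ is admissible. Indeed, for $j\in T$ the class $-S_T|_{S_j}=(X_0-S_T)|_{S_j}$ is effective, and for $j\notin T$ the degree changes only by $O(1)$. For $j\in T$, the Hodge index theorem gives $v_j\leq\delta^2m^2\leq\lambda$. So \eqref{e-twist} lowers $\Phi$ by at least $\lambda/4>1$, which is impossible. This proves the first inequality.

It follows that every $(D+S_j,I)$ is admissible. Now \eqref{e-twist} gives $v_j\geq\frac32\lambda-2\geq\lambda$.
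\end{proof}

Let $\mu_p\geq1$ be the multiplicities of $\mathfrak b_j$ at its base points, including the infinitely near ones. Then $\sum\mu_p^2$ is the multiplicity of $\mathfrak b_j$, which is at most $2\len(\OO_{S_j}/\mathfrak b_j)$ by Lech's inequality. The restriction $M_j$ of $M$ to the strict transform of $S_j$ therefore satisfies
\begin{equation}\label{e-Mj}
M_j^2=(L_j-N_j)^2-\sum\mu_p^2\geq\lambda,\qquad\delta m<M_j\cdot\omega_j=O(m).
\end{equation}
This proves (1). It also shows that $\sum\mu_p^2=O(m^2)$.

\medskip\noindent\emph{Step 4: curves of small degree.}
If $\pi(\Gamma)$ is a point, then $M\cdot\Gamma=-E\cdot\Gamma\geq0$. So suppose that $\Gamma$ maps onto a curve $C$ with degree $k$. In this step we assume that $|C|\leq\delta m$.

Let $\nu:C^\nu\to C$ be the normalization, and let $\mathcal V$ be $\nu^*I$ modulo torsion. Let $\mathcal V'$ be the last quotient in the Harder--Narasimhan filtration of $\mathcal V$, with rank $\rho$ and slope $\mu$. The image $\mathcal G$ of $I\to\nu_*\mathcal V'$ has finite colength in $\nu_*\mathcal V'$, so $\chi(\mathcal G)\leq\rho(\mu+1)$.

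The kernel $I'$ of $I\to\mathcal G$ contains $I_C\cdot I$. Hence passing from $I$ to $I'$ increases $N_j$ by at most $C$ if $C\subset S_j$, and does not change it otherwise. By Claim \ref{cl-vol}, $(D,I')$ is admissible. Therefore
\[
-1\leq\Phi(D,I')-\Phi(D,I)=\chi_L(\mathcal G)\leq\rho\,(\mu+1+L\cdot C-\ve m|C|).
\]
On the normalization of $\Gamma$, the line bundle $\OO_W(-E)$ is a quotient of the pull-back of $\mathcal V$. Finite pull-backs preserve semistability, so $-E\cdot\Gamma\geq k\mu$. Thus
\[
M\cdot\Gamma\geq k(L\cdot C+\mu)\geq k(\ve m|C|-2)\geq\tfrac12\ve m\,k|C| .
\]

\medskip\noindent\emph{Step 5: curves of large degree.}
Suppose now that $|C|>\delta m$. For $m$ large, $C$ is not a double curve. By Lemma \ref{l-nonproj}, the component $S_j$ containing it is projective. The ideal $I$ is trivial at the generic point of $C$. So $M\cdot\Gamma=k\,M_j\cdot\widetilde C$, where $\widetilde C$ is the strict transform of $C$ on the strict transform of $S_j$.

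By \eqref{e-Mj}, for $\ve$ small the class $M_j-\ve m\,\omega_j$ lies in the positive cone, hence it is big. It is therefore negative on only finitely many curves. Let $\mathcal B$ be the set of curves $C$ with $|C|>\delta m$ on whose strict transforms it is negative, as $j$ varies. This set does not depend on $\pi$, and (2) follows.

Finally, let $n_p$ be the multiplicities of $C$ at the base points of $\mathfrak b_j$ that lie on it. We have $\sum n_p(n_p-1)\leq2p_a(C)=O(|C|^2)$. Since the $\mu_p$ are integers, the Cauchy--Schwarz inequality gives
\begin{align*}
\sum\mu_pn_p&\leq\sum\mu_p^2+\Big(\sum\mu_p^2\Big)^{1/2}\Big(\sum(n_p-1)^2\Big)^{1/2}\\
&=O(m^2)+O(m|C|).
\end{align*}
As $m<|C|/\delta$, we get $M_j\cdot\widetilde C=(L_j-N_j)\cdot C-\sum\mu_pn_p\geq-O(m|C|)$. This proves (3).
\end{proof}

We remove the exceptional set $\mathcal B$ by averaging over different values of $m$.

\begin{proof}[Proof of Theorem \ref{t-pol}]
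By resolution and semistable reduction \cite{KKMS73}, we may assume that $X$ is as in Section \ref{s-hodge}. Fix an integer $n$ with $(n-1)\ve/2\geq c+1$. Each set $\mathcal B$ in Proposition \ref{p-main} is finite and consists of curves of degree greater than $\delta m$. So we can choose $m_1<\dots<m_n$ for which these sets are pairwise disjoint.

Let $\pi:W\to X$ be a projective log resolution of $X_0$ and of the $n$ ideals, which is an isomorphism outside $X_0$. Let $M^{(1)},\dots,M^{(n)}$ be the corresponding classes, and put $M=\sum M^{(i)}/m_i$. Then
\[
M\cdot\Gamma\geq|\pi_*\Gamma|\quad\text{for every curve }\Gamma\subset W_0 ,
\]
and $M$ lies in the positive cone on the strict transform of each $S_j$.

Let $A$ be $\pi$-ample. A suitable curvature form of $A$ becomes positive near $W_0$ after adding the pull-back of a large Hermitian form on $X$. Hence for $0<\eta\ll1$ there is a Hermitian form $\omega_W$ such that $h=M+\eta A$ satisfies
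\[
h\cdot\Gamma\geq\int_\Gamma\omega_W\quad\text{for every curve }\Gamma\subset W_0 .
\]
An exceptional component of $W_0$ is projective, and $h$ restricts to a numerical class on it. This class is ample by the last inequality. On the strict transform of $S_j$, the class $h$ is in the positive cone and is positive on curves. So it contains a positive form, by Theorem \ref{t-buc}. This form is closed if $\omega_j$ is. The metrics obtained in this way give a double curve $C$ the area $h\cdot C$ on both sides.
\end{proof}

\begin{corollary}\label{c-pol}
Every degeneration with K\"ahler general fiber has a smooth projective modification which carries a polarization.
\end{corollary}

\begin{proof}
Let $X_1$ be the normalized base change in Theorem \ref{t-pol}, with Galois group $G$. Let $W_1\to X_1$ be the polarized projective modification. Let $W$ be the normalization of the main component of the fiber product of the $G$-conjugates of $W_1$. It is projective over $W_1$, and $G$ acts on it. By Lemma \ref{l-pol}, $W$, $W/G$ and a projective resolution of $W/G$ all carry polarizations.
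\end{proof}

\section{Existence of divisorial contractions and flips}\label{s-cont}

\begin{theorem}\label{t-step}
Let $X\to\Delta$ be a degeneration such that
\begin{enumerate}
\item the general fiber has non-negative Kodaira dimension,
\item $X$ is terminal and every component of $X_0$ is $\Q$-Cartier, and
\item $X$ carries a polarization $h$.
\end{enumerate}
Suppose that $K_X$ is negative on some curve of $X_0$. Then there is a non-trivial projective bimeromorphic morphism $g:X\to Z$ over $\Delta$ such that $-K_X$ is $g$-ample. The canonical model $X^+$ of $X$ over $Z$ again satisfies \textup{(1)--(3)}.
\end{theorem}

\begin{proof}
Let $S$ be a component of $X_0$. By adjunction, $(K_X+S)|_{\tS}\sim_\Q K_{\tS}+B'_S$. Here $B'_S\geq0$, and its support contains the curves over the non-normal locus of $S$. Since $X_0\sim0$, the class $-S|_{\tS}$ is effective. Thus
\begin{equation}\label{e-adj}
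K_X|_{\tS}\sim_\Q K_{\tS}+B_S,\qquad B_S\geq0 .
\end{equation}
We regard curves as elements of the dual of the space of degree functions.

\begin{claim}\label{cl-ray}
We can choose $h$ so that $\alpha=K_X+h$ is non-negative on all curves of $X_0$, and the $\alpha$-trivial curves span a single ray $R$. Moreover, if $\tS$ is projective, then every $\alpha$-trivial class in $\NE(\tS)$ is a non-negative combination of curves.
\end{claim}

\begin{proof}
Let $\tau$ be the least number such that $K_X+\tau h$ is non-negative on curves. It is finite by Lemma \ref{l-pol}(1), and it is positive. After rescaling $h$ we may assume that $\tau=1$.

Suppose that $\tS$ is projective. Write $\frac12h_S\equiv A+F$ with $A$ ample and $F\geq0$. By \eqref{e-adj}, a $(K_X+\frac12h)$-negative extremal ray of $\NE(\tS)$ is either $(K_{\tS}+A)$-negative or spanned by a component of $B_S+F$. So, by the cone theorem,
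\begin{equation}\label{e-cone}
\NE(\tS)=\NE(\tS)_{K_X+h/2\geq0}+\sum\R_{\geq0}[C_i]
\end{equation}
for finitely many curves $C_i$. If $\tS$ is not projective, it has only finitely many $K_X$-negative curves, by \eqref{e-adj} and Lemma \ref{l-nonproj}. Let $\mathcal C$ be the finite set of curves of $X_0$ obtained in these two ways.

Since $\tau=1$, the function $K_X+h$ vanishes on some members of $\mathcal C$. They span a polyhedral cone on which $h$ is positive. Choose a degree function $u$ which is non-negative on this cone and vanishes exactly on one extremal ray $R$. For $0<\eta\ll1$, the function
\[
\alpha=(K_X+\tfrac12h)+(\tfrac12h+\eta u)
\]
is non-negative on $\mathcal C$, and vanishes only on the members lying in $R$. Its second summand is a polarization. Hence $\alpha$ is non-negative on the first term of \eqref{e-cone}. By Zariski decomposition and the Hodge index theorem, it vanishes there only on non-negative combinations of curves contracted by $\tS\to S$. The claim follows on replacing $h$ by $h+\eta u$.
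\end{proof}

\begin{claim}\label{cl-neg}
If a component $S$ is covered by curves in $R$, then $S\cdot R<0$.
\end{claim}

\begin{proof}
Let $\ell$ be a general such curve. The other components of $X_0$ are non-negative on $\ell$, and $X_0\cdot\ell=0$. So if the claim fails, then every component has degree $0$ on $\ell$. By (1), $f_*\OO_X(nK_X)\neq0$ for some $n>0$, so $nK_X$ is linearly equivalent to an effective divisor. Its horizontal part does not contain $\ell$. Hence $K_X\cdot\ell\geq0$, which contradicts $K_X\cdot R<0$.
\end{proof}

We now construct $g$. There are three cases.

\medskip\noindent\emph{Case 1: $\alpha_S$ is big whenever $\tS$ is projective.}
Let $\Theta$ be the union of the curves in $R$. If $\tS$ is projective, the curves over $\Theta$ are finite in number and have negative definite intersection matrix, by the Hodge index theorem.

The same holds if $\tS$ is not projective. Otherwise, by Lemma \ref{l-nonproj}, these curves support a non-zero effective divisor $\Gamma$ with $\Gamma^2=0$. This divisor is not contracted by $\tS\to S$, so $K_X\cdot\Gamma<0$. But $B_S\cdot\Gamma=0$ and $K_{\tS}\cdot\Gamma\geq0$, contradicting \eqref{e-adj}. Theorem \ref{t-crit}(3) now gives $g$.

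\medskip\noindent\emph{Case 2: $\alpha_S=0$ for some projective $\tS$.}
By Claim \ref{cl-neg}, $-S$ agrees with a positive multiple of $h$ on the curves of $S$. So $-S|_S$ is ample by the Nakai--Moishezon criterion. Theorem \ref{t-crit}(1) contracts $S$ to a point.

\medskip\noindent\emph{Case 3: $\alpha_S\neq0$ and $\alpha_S^2=0$ for some projective $\tS$.}
By Claim \ref{cl-ray}, $\alpha_S$ is a non-negative combination of $\alpha$-trivial curves. It generates the radical of their span, so it is proportional to an integral class. Moreover,
\[
K_{\tS}\cdot\alpha_S\leq K_X\cdot\alpha_S=-h_S\cdot\alpha_S<0 .
\]
By Riemann--Roch, $\alpha_S$ is a positive multiple of the class of the general fiber $\ell$ of a $\mathbb P^1$-fibration $\tS\to T$.

The curves contracted by $\tS\to S$ are $\alpha$-trivial, so they lie in fibers. Hence $\ell$ avoids the finitely many singular points of $X$. Thus $K_X\cdot\ell$ and $S\cdot\ell$ are negative integers, with sum $-2+B'_S\cdot\ell$. Both must equal $-1$, and $B'_S\cdot\ell=0$. So outside finitely many special fibers, $S$ is a smooth $\mathbb P^1$-bundle in the smooth locus of $X$, with normal degree $-1$ on the fibers. It can be contracted there by Theorem \ref{t-crit}(2).

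Let $\Theta$ be a connected component of the image in $S$ of the special fibers. Choose a neighborhood $U$ of $\Theta$ in $X$ such that the preimage of $S\cap U$ in $\tS$ is the full preimage of finitely many small discs in $T$. Functions on these discs which vanish to high order at their centers descend to $S\cap U$. So there is a proper map $q:S\cap U\to T'$ onto a Stein curve, whose fibers are $\Theta$ and the curves $\ell$. The divisor $-S$ is $q$-ample.

Let $A$ be a positive Cartier multiple of $S\cap U$. By Serre vanishing, after shrinking $U$, we have $R^1q_*\OO_A(-lA)=0$ for $l\geq l_0$. Here we regard $q$ as a continuous map on $A$. For $l\geq1$, the sheaf $\OO_{l_0A}(-ll_0A)$ is filtered by sheaves $\OO_A(-iA)$ with $i\geq l_0$. So after replacing $A$ by $l_0A$, the vanishing holds for all $l\geq1$.

The nilradical of $\OO_A$ is filtered by coherent $\OO_S$-modules which, outside $\Theta$, are line bundles of positive degree on the fibers. So its $H^1$ is finite dimensional. Hence the functions in a subspace of finite codimension of $\OO(T')$ lift to $A$. Choose one which is non-constant on each branch of $T'$. After shrinking $U$, its lift is a proper map from $A$ to a disc. The Stein factorization $p:A\to A'$ of this map has the same fibers as $q$. By Theorem \ref{t-crit}(2), $p$ extends to $U$. A contraction onto a normal space is determined by its fibers, so the normalized local contractions glue to $g$.

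\medskip
In every case, $g$ contracts exactly those curves of $X_0$ that lie in $R$, and $-K_X$ is $g$-ample. The relative canonical model $X^+\to Z$ is small. Discrepancies do not decrease from $X$ to $X^+$, and they increase over the exceptional loci \cite[Lemma 3.38]{KM98}. So $X^+$ is terminal.

If $S$ is a component of $X_0$, then $S-aK_X$ is trivial on $R$ for some $a\in\Q$. By the relative base point free theorem it is a pull-back from $Z$. Hence the transform of $S$ on $X^+$ is $\Q$-Cartier.

Finally, $\alpha$ is the pull-back of a degree function $\alpha_Z$. In Case 3 this uses that $\alpha_S$ is a multiple of $\ell$. The function $\alpha_Z$ is positive on curves. It is also big on every projective component, because a projective component on which $\alpha$ is not big is covered by curves in $R$, and so is contracted. Thus $\alpha_Z$ is a polarization, and $X^+$ carries one by Lemma \ref{l-pol}(2).
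\end{proof}

\section{Minimal models}\label{s-mm}

\begin{proof}[Proof of Theorem \ref{t-mm}]
By Corollary \ref{c-pol}, we may assume that $X$ is smooth and polarized. We apply Theorem \ref{t-step} repeatedly. A step which contracts a divisor lowers either the number of components of $X_0$ or the second Betti number of the general fiber. So there are finitely many such steps.

The other steps are terminal flips, which terminate by Shokurov's argument \cite[Theorem 6.17]{KM98}. Namely, the number of exceptional divisors of discrepancy less than $1$ is finite. It drops at each flip, because the blow-up of a flipped curve has discrepancy $1$ after the flip and less than $1$ before it.

We reach a model $X'$ on which $K_{X'}$ is non-negative on the curves of $X'_0$. A $K_{X'}$-negative curve in a nearby fiber lies in a horizontal component of a fixed pluricanonical divisor. It would therefore specialize to an effective $1$-cycle of negative degree in $X'_0$. So there is no such curve.
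\end{proof}

\begin{proof}[Proof of Corollary \ref{c-kul}]
The general fiber of $X'$ is minimal, so its canonical bundle is torsion. Thus $K_{X'}$ is $\Q$-linearly equivalent to a vertical divisor. Subtracting a multiple of $X'_0$, we get $K_{X'}\sim_\Q-N$, where $N\geq0$ omits some component of $X'_0$.

Suppose that $N\neq0$. Choose a component $S$ which meets $N$ and is not contained in it. Then $N|_{\tS}$ is a non-zero effective divisor. Since $K_{X'}$ is non-negative on curves, $\tS$ is not projective. By \eqref{e-adj}, $\kappa(\tS)=-\infty$. So $\tS$ is of class VII. Our construction extracts only Moishezon surfaces. Hence $S$ is bimeromorphic to a component of $X_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-cpt}]
After blowing up, the fibration is a morphism $f:X\to T$ onto a smooth compact curve. Its general fiber $F$ has $\kappa(F)\geq0$, since $\kappa(X)\geq0$. For both fibrations we also have $\kappa(F)\leq0$ \cite{Uen75}. By the classification of surfaces and the hypothesis, $F$ is K\"ahler.

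Apply Theorem \ref{t-mm} near each point of $T$. Over a small punctured disc, the resulting map is the morphism which contracts each fiber of $f$ to its unique minimal model. So finitely many of these local models glue to a compact terminal $3$-fold $X'\to T$, with $K_{X'}$ non-negative on vertical curves. An effective pluricanonical divisor of $X'$ is vertical, because the general fiber has torsion canonical bundle. Hence $K_{X'}$ is non-negative on horizontal curves as well.
\end{proof}

\end{document}
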